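\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\T{\mathbb T}\def\Sp{\mathbb S}
\def\B{\mathcal B}\def\cN{\mathcal N}
\def\la{\lessapprox}
\def\bt{\mathbf t}\def\bn{\mathbf n}\def\bv{\mathbf v}

\begin{document}
\title[NLS on toric integrable surfaces]{Bilinear Strichartz estimates and the nonlinear Schr\"odinger equation on toric integrable surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Burq, G\'erard and Tzvetkov showed that the cubic Schr\"odinger equation on a Zoll surface is uniformly well-posed in $H^s$ for $s>1/4$. We extend this to every compact surface with toric integrable geodesic flow, with no twist or convexity assumption on the Hamiltonian in action variables. The class contains all Zoll surfaces and all positively curved surfaces of revolution. On the latter, $1/4$ is the exact threshold. In place of the clustering of the spectrum, the proof uses an equidistribution property of wave packets along curves in the invariant tori.
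\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $(M,g)$ be a smooth, closed, connected Riemannian surface. We consider
\begin{equation}\label{nls}
i\partial_tu+\Delta u=|u|^2u,\qquad u(0)=u_0 .
\end{equation}
Smooth data give global smooth solutions \cite{BrG}. Their stability at low regularity depends on the geometry, and we measure it as in \cite{BGT3}.

\begin{definition}
Problem \eqref{nls} is uniformly well-posed in $H^s(M)$ if each bounded set $E\subset H^s$ admits a time $T>0$ for which $u_0\mapsto u$ is uniformly continuous from $E\cap C^\infty$, with the $H^s$ distance, to $C([-T,T],H^s)$.
\end{definition}

This holds for $s>1/2$ on every surface \cite{BGT2}, and for $s>0$ on flat tori \cite{Bo,BD}. The main theorem of Burq, G\'erard and Tzvetkov in \cite{BGT3} gives it for $s>1/4$ on Zoll surfaces. In the other direction, it fails below $1/4$ on the round sphere \cite{BGT1}, and when there is a nondegenerate elliptic closed geodesic \cite{Th}.

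The proof in \cite{BGT3} uses that the eigenvalues of a Zoll surface stay within a bounded distance of the squares of an arithmetic progression. So do the sharp linear estimates of Huang and Sogge \cite{HS}. This structure is already absent on a slightly flattened sphere, where we know of no published result below $1/2$. We show that it is not needed.

\begin{definition}[\cite{TZ,LS}]
The geodesic flow of $M$ is toric integrable if $|\xi|_g$ is invariant under an effective Hamiltonian action of $\T^2$ on $T^*M\setminus0$ which commutes with dilations.
\end{definition}

Zoll surfaces are toric integrable. Indeed, the flow of a Zoll sphere is conjugate to that of a round sphere by a homogeneous canonical transformation (see \cite{We}, \cite{GG}, \cite[Appendix B]{ABHS}), and a Zoll projective plane is round \cite{Pr}. Flat tori are toric integrable as well. So are the \emph{simple surfaces of revolution}, that is, the spheres $d\varrho^2+f(\varrho)^2d\varphi^2$ whose profile $f$ has a single critical point, a nondegenerate maximum (\cite[II, \S6]{CdV}, \cite[\S1.1]{Ze}). Every positively curved surface of revolution is simple.

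\begin{theorem}\label{th1}
If the geodesic flow of $M$ is toric integrable, then \eqref{nls} is uniformly well-posed in $H^s(M)$ for every $s>1/4$. If $M$ is a simple surface of revolution, it is not uniformly well-posed for any $s\in[0,1/4)$.
\end{theorem}

The positive part follows from a linear statement. We say that $u_0$ has frequency $N$ if $\mathbf 1_{[N,2N]}(\sqrt{-\Delta})u_0=u_0$.

\begin{theorem}\label{th2}
Suppose that the geodesic flow of $M$ is toric integrable, and let $\varepsilon>0$. If $u_0,v_0$ have frequencies $N\ge L\ge1$, then
\begin{equation}\label{bil}
\|e^{it\Delta}u_0\;e^{it\Delta}v_0\|_{L^2([0,1]\times M)}\le C_\varepsilon L^{1/4+\varepsilon}\|u_0\|_{L^2}\|v_0\|_{L^2}.
\end{equation}
In particular $\|e^{it\Delta}u_0\|_{L^4([0,1]\times M)}\le C_\varepsilon N^{1/8+\varepsilon}\|u_0\|_{L^2}$.
\end{theorem}

\begin{remark}
In action variables, $|\xi|_g^2=F(I)$. The Hessian of $F$ has rank one on a Zoll surface. In our theorems it may be definite, indefinite or degenerate, and may change type arbitrarily often. The exponent $1/4$ in \eqref{bil} is optimal for every toric integrable metric on the sphere (Remark \ref{opt}). We do not settle the endpoint $s=1/4$. Nor do we treat integrable flows with hyperbolic closed geodesics, which are not toric.
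\end{remark}

The proof of Theorem \ref{th2} has three steps. The first concerns long times. We show that the wave packets of a linear solution are spread, with $L^2$ densities, along curves in the invariant tori, which we call fronts. A Fourier integral operator, as in \cite{We,CdV}, reduces this to an estimate for exponential sums. That estimate is close to the weighted inequalities of \cite{CIW,KW}. Our proof of it adapts the orthogonality argument of Demeter and Wu \cite{DW} (see also \cite{GLX}) and uses the broad--narrow method of \cite{BG}. The degenerate pairs of frequencies met there were studied in \cite{BMV}.

The second step, on time intervals of length $1/N$, is to count collisions of packets, using a Whitney decomposition in the manner of \cite{TVV,BHS}. When the Hessian of $F$ is indefinite, two fronts can travel together and collide far too often. But resonant frequencies form rectangles, and two perpendicular sides cannot both be tangent to the fronts. This gives the $L^4$ estimate. Caustics of arbitrary type are handled by Yomdin's method \cite{YC}.

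The third step removes the higher frequency from the bound, by means of a Strichartz estimate for traces on moving curves.

Section 2 deduces Theorem \ref{th1} from Theorem \ref{th2}. Sections 3, 4 and 5 carry out the three steps. The estimate for exponential sums is proved in Section 6.

\section{The nonlinear problem}

\subsection{Well-posedness}
By \cite[Theorem 3]{BGT3}, on any compact surface, estimate \eqref{bil} with a factor $L^{s_0}$ implies uniform well-posedness for all $s>s_0$. So the first part of Theorem \ref{th1} follows from Theorem \ref{th2}.

\subsection{Instability}
Results of this kind are announced in \cite{BGT3} and proved, under a nonresonance condition, in \cite{Th}. Here is a short argument for all simple surfaces of revolution. Normalize $\max f=1$, and consider functions $\psi=e^{iN\varphi}h(\varrho)$ with $\|\psi\|_2=1$. By the harmonic approximation, $-\Delta$ has on this sector a ground state $e_N$ with eigenvalue $E_N=N^2+O(N)$, a spectral gap $\gtrsim N$, and $\|e_N\|_4^4\sim N^{1/2}$.

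For $0<m\le2$, let $\psi_m$ minimize $\|\nabla\psi\|_2^2+\frac m2\|\psi\|_4^4$ among these functions. It is smooth and solves $-\Delta\psi_m+m|\psi_m|^2\psi_m=\omega_m\psi_m$. Comparison with $e_N$ gives $\|\nabla\psi_m\|_2^2\le E_N+CN^{1/2}$. After adjusting the phase, it follows that
$$\|\psi_m-e_N\|_2\lesssim N^{-1/4},\qquad \|\psi_m\|_\infty^2\lesssim\|h/f\|_{L^2(M)}\|h'\|_{L^2(M)}\lesssim N^{1/2}.$$
Pairing the equation with $e_N$ yields $\omega_m=E_N+m\|e_N\|_4^4(1+o(1))$.

Now $m^{1/2}e^{-i\omega_mt}\psi_m$ solves \eqref{nls}. Take $m=N^{-2s}$ and $m'=(1+\varepsilon)m$. The two data are bounded in $H^s$ and at distance $O(\varepsilon)+o(1)$. The two solutions are at distance $\gtrsim1$ at time $\pi/|\omega_m-\omega_{m'}|\sim\varepsilon^{-1}N^{2s-1/2}$. For $s<1/4$ this time tends to $0$, which proves the second part of Theorem \ref{th1}.

\section{Equidistribution along fronts}

\subsection{Reduction to the round sphere}
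By Lerman's classification \cite{Le}, toric integrability forces $S^*M$ to be $\T^3$ or a lens space. So $\pi_1(M)$ is abelian, and $M$ is a torus, a projective plane or a sphere. In the first case the metric is flat \cite{LS}. Then \eqref{bil} holds with $L^\varepsilon$, by the $L^4$ estimate of \cite{BD} and the argument of \cite[\S3.3]{BGT3}. The second case follows from the third by lifting to the double cover.

From now on $M$ is a sphere. By \cite[Theorem 1.2]{Le}, a homogeneous canonical transformation identifies the torus action with the one generated by $I=(|\xi|,\xi_\varphi)$ on the cotangent bundle of the round sphere $\Sp^2$. We identify the two phase spaces, and write $\alpha\cdot z$ for the action of $\alpha\in\R^2$. Then
$$p:=|\xi|_g^2=F(I),\qquad F(I)=I_1^2\,G(I_2/I_1),$$
where $G$ is smooth and positive on $[-1,1]$. We extend it to such a function on $\R$. By homogeneity,
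\begin{equation}\label{liou}
\xi\cdot dx=I\cdot d\alpha\quad\text{along every orbit.}
\end{equation}
Let $\mathsf I=((\frac14-\Delta_{\Sp^2})^{1/2},-i\partial_\varphi)$. Its joint spectrum lies in $(\mathbb Z+\frac12)\times\mathbb Z$.

\begin{lemma}\label{fio}
There is an elliptic Fourier integral operator $U:L^2(M)\to L^2(\Sp^2)$ of order $0$, associated with this transformation, such that $F(\mathsf I)U+U\Delta$ is bounded on $L^2$.
\end{lemma}

\begin{proof}
This is Weinstein's argument \cite{We}. On half-densities, $-\Delta$ and $F(\mathsf I)$ are pseudodifferential operators with the same principal symbol and zero subprincipal symbol (see \cite[I]{CdV} for the functional calculus). Since $H^1(T^*\Sp^2\setminus0,\mathbb Z)=0$, the Maslov bundle of the graph has a nonzero locally constant section. Take as principal symbol of $U$ its product with the Liouville half-density. By \cite[Theorem 25.2.4]{Ho}, $F(\mathsf I)U+U\Delta$ has order $1$, and its symbol of that order is a multiple of the Lie derivative of the symbol of $U$ along $H_p$. This derivative is zero.
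\end{proof}

\subsection{Wave packets}
Fix a small $\delta>0$. Let $N$ be large, $r=N^{-1/2}$, and let $R$ be a power of $2$ in $[N^\delta,N^{10\delta}]$. We write $X\la Y$ for $X\le C_\delta R^CY$, where the exponent $C$ does not depend on $\delta$. Data are normalized in $L^2$. Errors which are $O(N^{-k})$, with $k$ as large as we please, are called negligible and are omitted. Points $z=(x,\xi)$ of phase space satisfy $|\xi|\sim1$. The small dyadic constant $c$ depends only on $M$, and the constants in $O(c)$ do not depend on $c$.

A \emph{packet} at $(x_0,\xi_0)$ is a function of the form $r^{-1}e^{iN\xi_0\cdot(x-x_0)}a((x-x_0)/r)$ in a chart, with $a$ in a bounded subset of the Schwartz class. We use the following standard facts \cite{CF,CR}.
\begin{itemize}
\item Packets at $z,z'$ have inner product $O((1+d(z,z')/r)^{-k})$ for all $k$.
\item Gabor frames in charts give a Bessel family of packets $\phi_z$, indexed by a finite union of $r$-separated sets, such that $f=\sum\langle f,\phi_z\rangle\phi_z$ for $f$ of frequency comparable to $N$.
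\item A Fourier integral operator of order $0$ associated with a canonical transformation sends a packet to a packet at the image point.
\item Let $z(t)=(x_z(t),\xi_z(t))=\exp(N(t-t_0)H_p)z$. For $N|t-t_0|\le c$, the function $\phi_z(t)=e^{i(t-t_0)\Delta}\phi_z$ has the form
$$\phi_z(t,x)=r^{-1}e^{iN\psi_z}a_z\Big(t,\frac{x-x_z(t)}r\Big),\quad \psi_z=\xi_z(t)\cdot(x-x_z(t))+N(t-t_0)p(z),$$
where each $(N^{-1}\partial_t)^ka_z$ is bounded in the Schwartz class.
\end{itemize}
A dot denotes $N^{-1}\partial_t$. Let $d(z,z_0)\lesssim\theta$ with $\theta\ge Rr$, and put $x=x_{z_0}(t)+y$. At fixed $y$, Hamilton's equations give
\begin{equation}\label{phase}
\dot\psi_z-\dot\psi_{z_0}=(\dot\xi_z-\dot\xi_{z_0})\cdot(x-x_z)-\big[p(z)-p(z_0)-dp_{z_0(t)}(z(t)-z_0(t))\big].
\end{equation}
For $|y|\lesssim\theta$, this and all its dot derivatives are $O(\theta^2)$. Hence any sum $f=\sum c_z\phi_z(t)$ over such $z$, with bounded coefficients, satisfies
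\begin{equation}\label{slow}
\big|\partial_t^k\big[(e^{-iN\psi_{z_0}}f)(t,x_{z_0}(t)+y)\big]\big|\le C_kN^C(N\theta)^{2k}.
\end{equation}

\begin{remark}\label{opt}
Apply a parametrix of $U$ to the normalized harmonic $(x_1+ix_2)^N$. The result $f$ satisfies $\|f\|_2\sim1$ and $\|(\Delta+E)f\|_2\lesssim1$ for some $E\sim N^2$, and it is concentrated within $Rr$ of a closed geodesic. A fixed part of the mass of $e^{it\Delta}f$ therefore stays in this tube for $|t|\le c$. So $N^{1/8}\la\|e^{it\Delta}f\|_{L^4}$, and \eqref{bil} is optimal up to $\varepsilon$. By \cite[Remark 2.12]{BGT3}, the flow map is not $C^3$ near $0$ in $H^s$ for $0\le s<1/4$.
\end{remark}

\subsection{Fronts}
Consider exponential sums
$$w(t,\alpha)=\sum_\zeta c_\zeta e^{i(\alpha\cdot\zeta-t\Phi(\zeta))},\qquad \Phi(a,b)=a^2+P(b),\qquad \|w\|=\|c_\zeta\|_{\ell^2}.$$
Here $\zeta=(a,b)$ runs over the points of a translated lattice in $[-CN,CN]^2$, and $P$ is a real polynomial of degree at most $3$ with $|P''|\lesssim1$ on $[-CN,CN]$. Integrals in $\alpha$ are averages over a period. For $e=(1,\lambda)$ with $|\lambda|\le\sup|P''|^{1/2}$, set
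$$\|f\|_e=\Big\|\int\Big(\int_0^1|f(t,\alpha+\sigma e)|^2d\sigma\Big)^{1/2}d\alpha\Big\|_{L^2_t([-1,2])},$$
$$\|f\|_\B=\inf\Big\{\sum_i\|f_i\|_{e_i}:\ |f|\le\sum_if_i,\ f_i\ge0\Big\}.$$

\begin{proposition}\label{sums}
We have $\||w|^2\|_\B\la\|w\|^2$.
\end{proposition}

The proof is given in Section 6. By Duhamel's formula and the Cauchy--Schwarz inequality, any $w$ with spectrum in the same set then satisfies
\begin{equation}\label{duh}
\||w|^2\|_\B\la\|w(0)\|_{L^2_\alpha}^2+\|(i\partial_t-\Phi(D))w\|^2_{L^2_{t,\alpha}}.
\end{equation}

A \emph{front} is a curve $\Gamma(\sigma)=(\sigma e)\cdot z$, with $\sigma$ in a subinterval of $[0,1]$, where $|e|\lesssim1$ and $e\cdot I(z)=p(z)^{1/2}$. The geodesic flow maps it to a front with the same $e$. A \emph{family of fronts} is a measure $\pi$ on pairs $(\Gamma,h)$, where $h(\sigma)\ge0$ is a density. For a subset $E$ of phase space, put
$$\nu(E)=\int\|h\|_{L^1(\Gamma^{-1}E)}\,d\pi,\qquad \mu(E)=\int\|h\|_{L^2(\Gamma^{-1}E)}\,d\pi .$$
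Cover $[0,1]$ by boundedly overlapping intervals $J$ of length comparable to $c/N$, each a union of two dyadic intervals. Let $\chi_J$ be a subordinate partition of unity, smooth at that scale.

\begin{proposition}\label{fronts}
Let $u=e^{it\Delta}u_0$, where $u_0$ has frequency $N$. For each $J$ there are $t_J\in J$ and a family of fronts such that the coefficients $c_z=\langle u(t_J),\phi_z\rangle$ satisfy
\begin{equation}\label{dom}
|c_z|^2\lesssim\nu(B(z,Rr)).
\end{equation}
If $\mu_J$ denotes $\mu(T^*M)$ for this family, then $\sum_J\mu_J^2\la N$.
\end{proposition}

\begin{proof}
Take a frame $(\phi'_y)$ on $\Sp^2$ and set $w_y(t,\alpha)=\langle Uu(t),e^{-i\alpha\cdot\mathsf I}\phi'_y\rangle$. For fixed $\alpha$, the functions $e^{-i\alpha\cdot\mathsf I}\phi'_y$ form a frame of packets at the points $\alpha\cdot y$. Expand $Uu$ in this frame, apply a parametrix of $U$, and average in $\alpha$. This gives
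\begin{equation}\label{avg}
|\langle u(t),\phi_z\rangle|^2\la\sum_y\int|w_y(t,\alpha)|^2\,\mathbf 1_{d(\alpha\cdot y,z)<Rr}\,d\alpha .
\end{equation}
Since $\||\mathsf I-NI(y)|^k\phi'_y\|_2\lesssim N^{k/2}$, the spectrum of $w_y$ lies within $RN^{1/2}$ of $I^0=NI(y)$. Use the uniformly invertible linear coordinates
$$a=\nabla\sqrt F(I^0)\cdot I,\qquad b=I_2-(I^0_2/I^0_1)I_1 .$$
By homogeneity $F=a^2\widetilde G(b/a)$, with $\widetilde G(0)=1$ and $\widetilde G'(0)=0$. On the spectrum of $w_y$, Taylor's formula gives
$$F=a^2+\tfrac12\widetilde G''(0)b^2+\tfrac16\widetilde G'''(0)b^3/a(I^0)+O(R^4).$$
So \eqref{duh}, Lemma \ref{fio} and Bessel's inequality yield $\sum_y\||w_y|^2\|_\B\la1$.

Choose decompositions $|w_y|^2\le\sum_if_{y,i}$ which nearly attain these norms. Each direction $e_i$ is a linear form $a+\lambda b$, so $e_i\cdot I(y)=p(y)^{1/2}$. At time $t$, take the fronts $(\alpha+\sigma e_i)\cdot y$ with densities $R^Cf_{y,i}(t,\alpha+\sigma e_i)$, summed over $y,i$ and averaged over $\alpha$. Then \eqref{avg} gives \eqref{dom}, and the total weight $\mu(t)$ satisfies $\int\mu(t)^2dt\la1$. Choose $t_J$ at which $\mu(t)^2$ is at most its mean over $J$.
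\end{proof}

\section{From fronts to the $L^4$ estimate}

\subsection{Localization}\label{loc}
Fix $J$ and write $u=\sum c_z\phi_z(t)$, with $t_0=t_J$. Cut the fronts into short pieces, and sort them into boundedly many classes according to their position and their vector $e$. Assign each $z$ to a class for which \eqref{dom} still holds. The list of classes does not depend on $J$, and by the triangle inequality we may treat one class at a time.

We may thus assume that all centres and fronts lie within $O(c)$ of a point $(x_*,\xi_*)$, and that in normal coordinates at $x_*$,
\begin{equation}\label{tang}
\partial_\sigma x_{\Gamma(\sigma)}(t)=\bt+O(c)\qquad(t\in J)
\end{equation}
for a fixed bounded vector $\bt$. By \eqref{liou}, $\xi_*\cdot\bt\gtrsim1$. So the angle between the lines $\R\bt$ and $\xi_*^\perp$ is at least $2c_1$, where $c_1\in(0,1/10)$ depends only on $M$. We take $c\ll c_1$.

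Let $A$ be a cube of side $c\theta$ in phase space, with $\theta\ge Rr$. We write $u_A=\sum_{z\in A}c_z\phi_z(t)$, and $x_A(t)$ for the trajectory of its centre. Let $A^*$ be the $C\theta$-neighbourhood of $A$ and $T_A=\{(t,x):t\in J,\ |x-x_A(t)|\le C\theta\}$, where $C$ may grow from line to line. By \eqref{dom} and \eqref{tang},
\begin{equation}\label{mass}
\sum_{z\in A}|c_z|^2\la\theta^{1/2}\mu(A^*).
\end{equation}

\subsection{Summation over tubes}
The next lemma is all that we need to know about caustics.

\begin{lemma}\label{yom}
Let $r\le\theta\le1$, $x_0\in M$, and let $X(\alpha)$ be the base point of $\alpha\cdot z$. The set $\{I(z)\cdot\alpha:\ |\alpha|\le C,\ d(X(\alpha),x_0)\le C\theta\}$ is covered by $\la1$ intervals of length $\theta$.
\end{lemma}

\begin{proof}
Embed $M$ in a Euclidean space and fix $k\ge1/\delta$. Cover $\{|\alpha|\le C\}$ by $O(R)$ squares of side $\theta^{1/k}$. On each square, $X$ is within $O(\theta)$ in $C^1$ of a polynomial map $Q$ of degree $k$. The semialgebraic subset $\{|Q-x_0|\le C'\theta\}$ of the square has $O(1)$ components. Any two points of a component are joined in it by a semialgebraic path of bounded complexity \cite[Chapter 4]{YC}. Such a path has bounded length, and each coordinate of $Q$ has $O(1)$ intervals of monotonicity on it. So $X$ has variation $O(\theta)$ along the path. By \eqref{liou}, so does $I(z)\cdot\alpha$.
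\end{proof}

\begin{lemma}\label{sum}
Let $m$ be any measure on $J\times M$, and let $A$ range over a set of dyadic cubes of side $c\theta$. If $f_A$ is supported in $T_A$ and $\|f_A\|_{L^2(m)}\le\mu(A^*)$, then
$$\Big\|\sum_Af_A\Big\|_{L^2(m)}\la\mu\Big(\bigcup_AA^*\Big).$$
\end{lemma}

\begin{proof}
We may assume that $\theta$ is small. For an invariant metric, choose a maximal $\theta$-separated set of orbits $o=\T^2\cdot z_o$. Assign to $A$ an orbit $o$ and $\alpha_A\in[0,2\pi]^2$ with $d(A,\alpha_A\cdot z_o)\le\theta$. Give it the label $k=\lfloor I(z_o)\cdot\alpha_A/\theta\rfloor$.

Fix $o$. The flow commutes with the action, so Lemma \ref{yom}, applied to $z_o(t)$, shows that the tubes through a given point carry $\la1$ labels. Hence
$$\Big\|\sum_{A\in o}f_A\Big\|_{L^2(m)}\la\Big(\sum_k\Big(\sum_{A\in(o,k)}\mu(A^*)\Big)^2\Big)^{1/2}.$$
Suppose that a front meets $A^*$ and $A'^*$ at parameters $\sigma,\sigma'$, where $A,A'\in(o,k)$. Then $\alpha_{A'}-\alpha_A-(\sigma'-\sigma)e$ moves $z_o$ by $O(\theta)$. Since $I(z_o)\cdot e\sim1$, Lemma \ref{yom} confines $\sigma'-\sigma$ to $\la1$ intervals of length $\theta$. So a front meets $\la1$ sets $A^*$ with given $(o,k)$. By Minkowski's inequality, the right side above is $\la\int\|h\|_{L^2(\Gamma^{-1}\bigcup A^*)}d\pi$, the integral being over the fronts within $C\theta$ of $o$. Each front is that close to $O(1)$ of the orbits, so we can sum over $o$.
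\end{proof}

\subsection{Collisions}
Given $\theta_0\ge R^3r$, a Whitney decomposition in phase space gives
\begin{equation}\label{whit}
|u|^2=\sum_{\theta\ge\theta_0}\ \sum_{A\sim A'}u_A\overline{u_{A'}} .
\end{equation}
Here $\theta$ is dyadic, $A,A'$ have side $c\theta$, and each cube has $O(1)$ partners. If $\theta>\theta_0$, then $d(A,A')\sim\theta$ and the pair is \emph{separated}. If $\theta=\theta_0$, then $d(A,A')\lesssim\theta$ and the pair is \emph{terminal}.

Say that $z,z'$ \emph{collide} if $|x_z(t)-x_{z'}(t)|\le Rr$ for some $t\in J$. We discard the pairs of cubes with no collision. For any other separated pair there is a vector $\bn$, with $|\bn|\sim1$, such that
\begin{equation}\label{rel}
\xi_z-\xi_{z'}=\theta(\bn+O(c)),\qquad \dot x_z-\dot x_{z'}=2\theta(\bn+O(c))
\end{equation}
for all $t\in J$ and all $z,z'$ within $c\theta$ of $A,A'$. Indeed, $z(t)-z'(t)$ varies by only $O(c\theta)$, and its $x$-component is $O(c\theta)$ at a collision. The pair is \emph{good} if the angle between $\R\bn$ and $\R\bt$ is at least $c_1$, and \emph{bad} otherwise.

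\begin{lemma}\label{coll}
For a good pair, and for a terminal pair with $\theta_0\la r$,
$$\sum_{z\in A,\ z'\in A'\ \mathrm{collide}}|c_z|^2|c_{z'}|^2\la r\,\mu(A^*)^2 .$$
\end{lemma}

\begin{proof}
The terminal case is \eqref{mass}. For a good pair, fix two fronts. Consider the set of $(\sigma,\sigma')$ such that $\Gamma(\sigma),\Gamma'(\sigma')$ are within $Rr$ of $A,A'$ and their trajectories come within $CRr$ of each other. If $(\sigma_1,\sigma')$ and $(\sigma_2,\sigma')$ belong to it, with meeting times $t_1,t_2$, then
$$(\sigma_1-\sigma_2)(\bt+O(c))+2N(t_1-t_2)\theta(\bn+O(c))=O(Rr).$$
So $|\sigma_1-\sigma_2|\lesssim Rr$, and likewise in the other variable. By Schur's test, the integral of $h(\sigma)h'(\sigma')$ over this set is $\la r\|h\|_{L^2(\Gamma^{-1}A^*)}\|h'\|_{L^2(\Gamma'^{-1}A^*)}$. Integrate over both fronts and use \eqref{dom}.
\end{proof}

\begin{lemma}\label{rect}
Let $A\sim A'$ be separated, $z_1,z_2\in A$ and $z_3,z_4\in A'$. The integral $\iint\chi_J\phi_{z_1}\overline{\phi_{z_2}}\phi_{z_3}\overline{\phi_{z_4}}$ is negligible unless $z_1,z_3$ collide and, at every time of collision, the points $x_j$ are within $O(Rr)$ of each other and
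$$\xi_1-\xi_2+\xi_3-\xi_4=O(R^2r),\qquad \langle\xi_1-\xi_2,\xi_1-\xi_4\rangle_g=O(R^2r\theta).$$
\end{lemma}

\begin{proof}
By \eqref{rel}, the collision lasts a time $O(Rr/N\theta)$. During it, each $z_j(t)-z_1(t)$ changes by $O(Rr)$. So it suffices to consider one time $t_1$ at which the four packets meet. Put $t=t_1+rt'/(N\theta)$ and $x=x_1(t)+ry'$. The integral is concentrated in $|(t',y')|\lesssim R$, and the amplitude has bounded derivatives. By \eqref{phase}, the phase $N(\psi_1-\psi_2+\psi_3-\psi_4)$ has bounded derivatives of order at least two. Its gradient in $(t',y')$ is
$$\Big(\frac{|\xi_2-\xi_1|_g^2-|\xi_3-\xi_1|_g^2+|\xi_4-\xi_1|_g^2}{r\theta},\ \frac{\xi_1-\xi_2+\xi_3-\xi_4}r\Big)+O(R).$$
Integration by parts shows that the integral is negligible unless this is $O(R^2)$, which gives the stated conditions.
\end{proof}

Write $\|\cdot\|_J$ for the norm of $L^2(\chi_J\,dt\,dx)$.

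\begin{lemma}\label{good}
For a good pair, $\|u_Au_{A'}\|_J^2\la r\mu(A^*)^2$.

Suppose instead that the pair is separated, and that we keep only the packets for which $p^{1/2}$ lies in an interval of length $\omega\in[r,c\theta]$. Then $\|u_Au_{A'}\|_J^2\la(\omega/\theta)\,r\mu(A^*)^2$.
\end{lemma}

\begin{proof}
For colliding $z_1,z_3$ we have $\|\phi_{z_1}\phi_{z_3}\|_J^2\la r^{-2}\cdot r/(N\theta)=r/\theta$. By Lemma \ref{rect}, this product is orthogonal to $\phi_{z_2}\phi_{z_4}$ unless $x_2$ is within $O(Rr)$ of $x_1$ and $\xi_2$ is within $O(R^2r)$ of the circle with diameter $[\xi_1,\xi_3]$. This leaves $\la\theta/r$ choices of $z_2$, and then $\la1$ choices of $z_4$. Schur's test and Lemma \ref{coll} give the first claim.

In the second situation, a collision gives $\langle\xi_1-\xi_3,\xi_1+\xi_3\rangle_g=O(c\theta)$. So $\bn$ is within an angle $O(c)$ of $\xi_*^\perp$, and the pair is good. Moreover $|\langle\xi_1-\xi_2,\xi_1+\xi_2\rangle_g|\la\omega$. Together with Lemma \ref{rect}, this gives $|\xi_1-\xi_2|\la\omega$. Only $\la\omega/r$ choices of $z_2$ remain.
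\end{proof}

\begin{proposition}\label{L4}
We have $\||u|^2\|_J\la r^{1/2}\mu_J$. Consequently $\|e^{it\Delta}u_0\|^4_{L^4([0,1]\times M)}\la N^{1/2}$.
\end{proposition}

\begin{proof}
Take $\theta_0=R^3r$. By Lemma \ref{sum}, it suffices to prove for every pair that
\begin{equation}\label{pair}
\|u_Au_{A'}\|_J^2\la r\mu(A^*)^2 .
\end{equation}
For good pairs this is Lemma \ref{good}. A terminal pair involves $\la1$ packets, each with $\||\phi_z|^2\|_J\lesssim1$, so \eqref{mass} applies.

Let $A\sim A'$ be bad. In $\iint\chi_J|u_A|^2|u_{A'}|^2$, expand both $|u_A|^2$ and $|u_{A'}|^2$ by \eqref{whit}. Suppose that $z_1,z_2$ come from a bad pair of subcubes of $A$, at scale $\theta'>R^3r$. Then $\xi_1-\xi_2$ and $\xi_1-\xi_4$ are both nearly parallel to $\bt$, so their inner product has size $\gtrsim\theta\theta'$. By Lemma \ref{rect} such terms are negligible, and the same holds for bad pairs in $A'$. Only good and terminal pairs remain in the two expansions. By the cases already proved and Lemma \ref{sum}, each remaining sum has norm $\la r^{1/2}\mu(A^*)$. The Cauchy--Schwarz inequality gives \eqref{pair}.

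The last assertion follows from $\sum_J\mu_J^2\la N$.
\end{proof}

\section{The bilinear estimate}

Let $u=e^{it\Delta}u_0$ and $v=e^{it\Delta}v_0$. We must prove that
\begin{equation}\label{goal}
\int_0^1\!\!\int_M|u|^2|v|^2\lesssim L^{1/2+\varepsilon}.
\end{equation}

\subsection{Traces on curves}
This subsection does not use integrability. Fix a family of unit speed curves $\gamma$ of length at most $1$, bounded in $C^\infty$. Put $H[v](t)=\sup_\gamma\|v(t)\|_{L^2(\gamma)}$.

\begin{lemma}\label{trace}
If $v$ is a linear solution with frequencies comparable to $L$, then $\|H[v]\|_{L^4}\lesssim\|v_0\|_2$ on time intervals of length $O(1/L)$.
\end{lemma}

\begin{proof}
It suffices to treat a measurable choice $t\mapsto\gamma_t$ on an interval of length $c/L$. After cutting the curves and splitting the set of times, we may assume that all $(\gamma_t,\gamma_t')$ lie in one ball of radius $c$ in $TM$.

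Let $\beta\in C_0^\infty(0,\infty)$. The parametrix of \cite{BGT2} and stationary phase show that, for $|t|\le c/L$, the kernel of $e^{it\Delta}\beta(-\Delta/L^2)$ is
$$t^{-1}e^{id(x,y)^2/4t}b_t(x,y)+O\big(L^2(1+L^2|t|+Ld(x,y))^{-10}\big).$$
Here $b_t=0$ if $|t|\le L^{-2}$, $b_t$ is supported in $d(x,y)\lesssim L|t|$, and $|\nabla^kb_t|\lesssim(L|t|)^{-k}$. Regard this kernel as an operator between two of our curves. By Schur's test, the error has norm $\lesssim L(1+L^2|t|)^{-9}\lesssim|t|^{-1/2}$. For the main term $T$, the mixed second derivative of $d^2$ along the curves is $-2+O(c)$. Integration by parts bounds the kernel of $TT^*$ by $CL|t|^{-1}(1+L|\sigma-\sigma'|)^{-2}$. So $\|T\|\lesssim|t|^{-1/2}$ as well. The lemma follows by the $TT^*$ argument in time and the Hardy--Littlewood--Sobolev inequality.
\end{proof}

We now prove \eqref{goal} for $N\ge L^6$. The function $V=|v|^2$ satisfies $|\partial_t^j\nabla^kV|\lesssim L^{2+2j+k}$. Since $L^3r\le1$, the function $V\phi_z(t)/(1+V(t,x_z(t)))$ is a packet at $z(t)$. Schur's test gives, for any $t'\in J$,
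$$\int_J\!\int_M|u|^2V\lesssim\sup_z\int_J\big(1+V(t,x_z(t))\big)dt\lesssim N^{-1}\big(1+H[v](t')^2\big),$$
because $V(t)=V(t')+O(L^4/N)$. Average in $t'$ and sum over $J$. By Lemma \ref{trace}, $\int_0^1H[v]^2dt\lesssim L^{1/2}$, and \eqref{goal} follows.

\subsection{Separated pairs}
Now let $N\le L^6$ and $R\sim N^\delta$. Powers of $R$ are then acceptable losses, and Sections 3 and 4 apply to $v$ with the same $R$. If $N\le R^{20}L$, then \eqref{goal} follows from Proposition \ref{L4} and H\"older's inequality. So assume $R^{20}L\le N$.

Put $\ell=L^{-1/2}$, and mark the objects attached to $v$ with a tilde. Its coefficients are denoted by $d_y$. Restrict $u$ and $v$ to one class each, as in \S\ref{loc}. We may assume $d(x_*,\tilde x_*)=O(c)$ and use one chart. Fix an interval $\tilde J$ for $v$, and set
$$X_{\tilde J}^2=\frac1{N\ell}\sum_{J\cap\tilde J\ne\emptyset}\mu_J^2 .$$
We shall prove that
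\begin{equation}\label{main}
\sum_J\iint\chi_J\tilde\chi_{\tilde J}|u|^2|v|^2\la\ell^{1/2}\,\tilde\mu_{\tilde J}\,X_{\tilde J}.
\end{equation}
Since $\sum\tilde\mu_{\tilde J}^2\la L$ and $\sum X_{\tilde J}^2\la1/\ell$, this implies \eqref{goal}.

Expand $|u|^2$ by \eqref{whit} with
$$\theta_0=R^3(N\ell)^{-1/2}=R^3(\ell L/N)^{1/2}.$$
Consider first a separated pair, with $z\in A$ and $z'\in A'$. By the form of the packets, the space-time Fourier transform of $\chi_J\phi_z\overline{\phi_{z'}}$ is concentrated in
$$|\eta|\sim N\theta,\qquad|\tau+N^2(p(z)-p(z'))|\lesssim RN^{3/2}.$$
For the same reason, that of $\tilde\chi_{\tilde J}|v|^2$ is concentrated in $|\eta|\lesssim L$, $|\tau|\lesssim L(|\eta|+RL^{1/2})$. So the term contributes only if
$$\theta\lesssim L/N,\qquad|p(z)^{1/2}-p(z')^{1/2}|\le\omega:=C(Rr+L\theta/N).$$
The first condition and the choice of $\theta_0$ force $\theta\gtrsim\ell$. Hence $\omega/\theta\la r/\ell$, and also $\omega\ll c\theta$.

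Split the range of $p^{1/2}$ into intervals of length $\omega$, and keep the products from equal or adjacent intervals. Since $p$ is constant on a front, each front is needed in \eqref{dom} for only $O(1)$ intervals. For each interval, apply the second part of Lemma \ref{good} and Lemma \ref{sum} to the corresponding subfamily. Then sum over intervals and scales. The separated part of $|u|^2$ is thereby replaced by a function $W_J$ with
$$\|W_J\|_J^2\la\frac r\ell\,r\mu_J^2=\frac{\mu_J^2}{N\ell}.$$
By the Cauchy--Schwarz inequality and Proposition \ref{L4} for $v$, its contribution satisfies \eqref{main}.

\subsection{Terminal pairs}
It remains to treat the terminal pairs $A\sim A'$. Expand $|v|^2$ by \eqref{whit} into pairs $B\sim B'$ at scales $\vartheta\ge\vartheta_0=R^7\ell$. We fix $\vartheta$, at the cost of a logarithm. Comparing spatial frequencies, we may assume
\begin{equation}\label{freq}
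(L\vartheta)^2+(N\theta_0)^2\lesssim R^{14}N/\ell .
\end{equation}
We may also assume that, if $B\sim B'$ is separated, its vector $\tilde\bn$ is within an angle $O(c)$ of $\xi_*^\perp$. To see this, integrate by parts in $t$ along the curves $x=x_A(t)+\mathrm{const}$. If the angle is larger, the phase of $\tilde\phi_y\overline{\tilde\phi_{y'}}$ has derivative of size $\gtrsim NL\vartheta\ge R^7N/\ell$, while its $k$-th derivative is $O(N^kL\vartheta)$. By \eqref{slow}, each derivative of the other factors costs only $R^6N/\ell$.

From now on we take absolute values. For $j=1,2$ define the coarse density of $u$,
$$\rho_j(t,x)=\ell^{-2}\sum_{J\cap\tilde J\ne\emptyset}\mathbf 1_J(t)\sum_z|c_z|^2\,\mathbf 1_{|x-x_z(t)|\le R^j\ell}.$$
Divide the tube $T_B$ into boxes $q$ which move with $x_B(t)$, have spatial side $\ell$, and last a dyadic time interval of length comparable to $\ell/(L\vartheta)$. Let $v_q$ be the sum of those terms of $v_B$ whose trajectories pass within $R\ell/10$ of $q$, and let $m_q$ be the sum of their $|d_y|^2$. Define $m'_q$ in the same way from $B'$.

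\begin{lemma}\label{box}
We have
$$\sum_J\sum_{A\sim A'}\iint_q\chi_J|u_Au_{A'}v_Bv_{B'}|\la\|\rho_1\|_{L^2(q)}(m_qm_q')^{1/2}.$$
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality, it suffices to bound the sum of the integrals of $|u_A|^2|v_q|^2$ by $\|\rho_1\|_{L^2(q)}m_q$. Divide time into dyadic intervals $S$ of length comparable to $R^{-20}\ell/N$. On each $S$, remove from $u_A$ the packets which stay farther than $R\ell/10$ from $q$. Let $m_{A,S}$ be the sum of the remaining $|c_z|^2$.

By \eqref{slow}, \eqref{freq} and Taylor's formula, $u_A$ and $v_q$ are, in their own moving frames and up to unimodular factors, polynomials of bounded degree in $t\in S$. Their suprema over $S$ are therefore controlled by their quadratic means:
$$\int\sup_{t\in S}|u_A(t,x_A(t)+y)|^2dy\lesssim m_{A,S},$$
$$|v_q(t,x)|^2\lesssim\frac1{|S|}\int_S|v_q(t',x-x_B(t)+x_B(t'))|^2dt'.$$
The curves $t\mapsto x_A(t)-x_B(t)+\mathrm{const}$ have speed comparable to $N$, and are bounded in $C^\infty$ when parametrized by arclength. Thus
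$$\iint_{q\cap\{t\in S\}}|u_A|^2|v_q|^2\lesssim\frac{m_{A,S}}{N|S|}\int_SH[v_q]^2dt'.$$
On $q\cap\{t\in S\}$ we have $\sum_{J,A}m_{A,S}\le\ell^2\rho_1$. So the total is
$$\la\ell^{-1}\iint_q\rho_1H[v_q]^2\lesssim\|\rho_1\|_{L^2(q)}\|H[v_q]\|_{L^4(\tilde J)}^2 .$$
Lemma \ref{trace} concludes the proof.
\end{proof}

We need one bound on the density. Let $m$ be a measure such that $m(T_A)\la\ell^2/N$ for every tube of $u$ at scale $\theta=R^2\ell$. By \eqref{mass}, the part of $\rho_2$ coming from $A$ has $L^2(m)$ norm $\la(N\ell)^{-1/2}\mu(A^*)$. Lemma \ref{sum} then gives
\begin{equation}\label{rho}
\|\rho_2\|_{L^2(m)}\la X_{\tilde J}.
\end{equation}
This applies in particular to Lebesgue measure. To estimate
$$\Sigma=\sum_{B\sim B'}\sum_q\|\rho_1\|_{L^2(q)}(m_qm'_q)^{1/2},$$
we distinguish two cases, according to the direction $\tilde\bt$ of the fronts of $v$.

\smallskip
\emph{Case 1: $\R\tilde\bt$ makes an angle at least $\pi/4$ with $\xi_*^\perp$.} Every remaining pair $B\sim B'$ is then good or terminal. Two packets counted in $m_q$ and $m_q'$ collide, and by \eqref{rel} they share $\la1$ boxes. Lemma \ref{coll} gives $\sum_qm_qm_q'\la\ell\,\tilde\mu(B^*)^2$. Hence
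$$\Sigma\la\ell^{1/2}\sum_B\|\rho_1\|_{L^2(T_B)}\tilde\mu(B^*)=\ell^{1/2}\iint\rho_1\sum_Bf_B,\qquad f_B=\frac{\tilde\mu(B^*)\,\rho_1\mathbf 1_{T_B}}{\|\rho_1\|_{L^2(T_B)}}.$$
By Lemma \ref{sum} for $v$ and \eqref{rho}, $\Sigma\la\ell^{1/2}\tilde\mu_{\tilde J}X_{\tilde J}$.

\smallskip
\emph{Case 2: $\R\tilde\bt$ makes an angle at least $\pi/4$ with $\R\xi_*$.} For a front $\tilde\Gamma$ of $v$, let $m_{\tilde\Gamma}$ be the image of $dt\,d\sigma$, $t\in\tilde J$, under $(t,\sigma)\mapsto(t,x_{\tilde\Gamma(\sigma)}(t))$. If two points of this surface lie in a tube $T_A$ of width $\theta$, then
$$(\sigma_1-\sigma_2)(\tilde\bt+O(c))-2N(t_1-t_2)(\xi_*+O(c))=O(\theta).$$
So $m_{\tilde\Gamma}(T_A)\lesssim\theta^2/N$, and \eqref{rho} applies to $m_{\tilde\Gamma}$.

Use $(m_qm_q')^{1/2}\le m_q+m_q'$. A packet $y$ is counted in $\la1/\ell$ boxes. For any $y'\in B(y,R\ell)$, the sum of $\|\rho_1\|_{L^2(q)}$ over these boxes is therefore $\la\ell^{-1/2}\cdot\ell\,\|\rho_2(t,x_{y'}(t))\|_{L^2(\tilde J)}$. By \eqref{dom} for $v$,
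$$\Sigma\la\ell^{1/2}\iint\tilde h(\sigma)\,\|\rho_2(t,x_{\tilde\Gamma(\sigma)}(t))\|_{L^2(\tilde J)}\,d\sigma\,d\tilde\pi\le\ell^{1/2}\tilde\mu_{\tilde J}\sup_{\tilde\Gamma}\|\rho_2\|_{L^2(m_{\tilde\Gamma})}.$$

In both cases we obtain \eqref{main}. Theorem \ref{th2} is now reduced to Proposition \ref{sums}.

\section{Exponential sums}

We prove Proposition \ref{sums}. Write $w_\Omega$ for the part of $w$ with spectrum in $\Omega$, and put $K=R^6$. Adding an affine function to $\Phi$ changes none of the norms $\||w|^2\|_e$. If the spectrum of $w$ lies in a strip $|a+\lambda b-a_0|\le W$ with $W\ge1$, then Sobolev's inequality on segments of direction $e=(1,\lambda)$ gives
\begin{equation}\label{strip}
\||w|^2\|_e\lesssim W\|w\|^2 .
\end{equation}

\subsection{An iteration of orthogonality}
Given linear coordinates, $0<\tau\le1$ and $\bv\in\R^2$, define
$$\cN_{\tau,\bv}(f)=\sup_{t_0}\Big\|\Big(\int_{|s|,|y|\le1}|f(t+\tau s,\alpha+\tau s\bv+y)|^2ds\,dy\Big)^{1/2}\Big\|_{L^2_t([t_0,t_0+1];L^1_\alpha)}.$$
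This norm is invariant under translations. We get an equivalent norm if we replace the unit box by a Schwartz weight $\varpi(s,y)\ge0$ which is at least $1$ on the box and has compactly supported Fourier transform. Moreover
\begin{equation}\label{mono}
\cN_{\tau,\bv}\lesssim\cN_{\tau',\bv'}\qquad\text{if }\tau\lesssim\tau'\text{ and }\tau|\bv-\bv'|\lesssim1 .
\end{equation}
Indeed, a bounded covering replaces $\bv$ by $\bv'$. Then average $t$ over intervals of length $\tau'$, and move this average inside $L^1_\alpha$ by Minkowski's inequality.

Let $w_1,w_2$ have spectra in convex sets $\Omega_1,\Omega_2$ on which $|\nabla\Phi-\bv|\lesssim1/\tau$. Expand $\int\varpi|w_1|^2|w_2|^2$. A term of $|w_1|^2$ with spatial frequency $\eta$ can interact with a term of $|w_2|^2$ with frequency $-\eta'$ only if $|\eta-\eta'|\lesssim1$. By the mean value theorem, comparison of the time frequencies then shows that both $\eta$ and $\eta'$ satisfy
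\begin{equation}\label{orth}
|\eta\cdot(\bv_1-\bv_2)|\lesssim1/\tau\qquad\text{for some }\bv_j\in\nabla\Phi(\Omega_j).
\end{equation}
Let $f_j$ be any partial sum of the expansion of $|w_j|^2$ containing all terms that satisfy \eqref{orth}. Then $\int\varpi|w_1w_2|^2=\int\varpi f_1f_2$, so
\begin{equation}\label{step}
\cN_{\tau,\bv}(w_1w_2)\lesssim\cN_{\tau,\bv}(f_1)+\cN_{\tau,\bv}(f_2).
\end{equation}

\begin{lemma}\label{cone}
Suppose that $\nabla^2\Phi=\mathrm{diag}(\pm1,\pm1)+O(1/K)$ and $|\nabla\Phi-\bv|\lesssim1/\tau$ on a convex set containing the spectrum of $w$. Let $\Lambda\le N^C$. There is a partial sum $f$ of $|w|^2$ which contains all terms with
$$|\eta_1|\le\Lambda,\qquad|\eta_2|\lesssim|\eta_1|/K+K^4,$$
and satisfies $\cN_{\tau,\bv}(f)\la\|w\|^2$. The same holds with the axes exchanged.
\end{lemma}

\begin{proof}
A Whitney decomposition in the first coordinate covers these terms by products $w_Q\overline{w_{Q'}}$ with no term in common. Here $Q,Q'$ are rectangles of size $\Lambda'\times\Lambda'/K$, where $\Lambda'$ is dyadic and $K^5\le\Lambda'\lesssim\Lambda+K^5$. Their vertical distance is $O(\Lambda'/K)$, and each has $O(1)$ partners. Their horizontal distance is comparable to $\Lambda'$, except when $\Lambda'=K^5$, where it is $O(\Lambda')$. Let $f$ be the sum of these products.

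Let $\bv'$ be a value of $\nabla\Phi$ on the spectrum of $w_Q$. If $\Lambda'\lesssim K^5$, pass to $\cN_{1,\bv'}$ by \eqref{mono}. In that frame the frequencies vary by at most $K^C$, and Sobolev's inequality gives the bound $K^C\|w_Q\|\|w_{Q'}\|$.

Otherwise $\tau\lesssim1/\Lambda'$, and we pass to $\cN_{1/\Lambda',\bv'}$. In \eqref{orth}, the vector $\bv_1-\bv_2$ has first component of size $\Lambda'$ and second component $O(\Lambda'/K)$. So in \eqref{step} we need only the terms of $|w_Q|^2$ and $|w_{Q'}|^2$ with
$$|\eta_2|\le\Lambda'/K,\qquad|\eta_1|\lesssim|\eta_2|/K+1 .$$
This is the problem we started from, with the axes exchanged and $\Lambda$ replaced by $\Lambda'/K$. Each step loses a factor $O(\log N)$, and the process ends after $O(1/\delta)$ steps. The factor $K^C$ is incurred only once.
\end{proof}

\begin{lemma}\label{trans}
In some linear coordinates, let $H_j=\nabla^2\Phi(\zeta^j)$ for $j=1,2$. Suppose that $\nabla\Phi(\zeta^1)-\nabla\Phi(\zeta^2)$ has length $\Lambda\in(0,N^C]$, and let $n$ be a unit vector orthogonal to it. Assume
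\begin{equation}\label{tr}
|H_j|\le K,\qquad|H_j^{-1}|\le K,\qquad|H_j(n,n)|\ge1/K .
\end{equation}
Let $w_j$ have spectrum in a convex set $\Omega_j\ni\zeta^j$ of diameter at most $K^{-20}\Lambda$, on which $|\nabla^2\Phi-H_j|\le K^{-20}$. Then $\|w_1w_2\|_\B\la\|w_1\|^2+\|w_2\|^2$.
\end{lemma}

\begin{proof}
In the original coordinates, $H_1$ is the quadratic form $2(a^2-\kappa b^2)$, with $\kappa=-P''/2$ evaluated at $\zeta^1$. If $\kappa\le0$, it dominates $a^2$. If $\kappa>0$, it is twice the product of the forms $a\pm\sqrt\kappa\,b$. Since $|H_1|\le K$, in either case some admissible vector $e=(1,\lambda)$ has length $\lesssim K^{1/2}$ in the new coordinates. If $\Lambda\le1$, we conclude by \eqref{strip}.

Otherwise put $\tau=1/\Lambda$ and $\bv=\nabla\Phi(\zeta^1)$. Cover the segment $[0,e]$ by unit balls and average over translations. This gives $\|w_1w_2\|_e\la\cN_{\tau,\bv}(w_1w_2)$. Apply \eqref{step}. The frequencies allowed by \eqref{orth} satisfy $d(\eta,\R n)\lesssim K^{-19}|\eta|+1$.

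For each $j$, take the basis formed by suitable multiples of $n$ and $(H_jn)^\perp$, in which $H_j=\mathrm{diag}(\pm1,\pm1)$. By \eqref{tr}, the change of basis has norm $\lesssim K^{5/2}$ and its inverse has norm $\lesssim K^{7/2}$. It changes $\cN$ by a factor at most $K^C$. In this basis, Lemma \ref{cone} applies to $w_j$ with velocity $\nabla\Phi(\zeta^j)$, and provides $f_j$.
\end{proof}

\subsection{Proof of Proposition \ref{sums}}
The function $\kappa=-P''/2$ is affine. Split the range of $b$ into one interval where $|\kappa|\le N^{-2}$, and $\la1$ intervals where $\kappa$ varies by a factor at most $1+R^{-20}$. On the first interval $P$ is affine up to $O(1)$. By the argument for \eqref{duh}, it may be replaced there by $N^{-2}b^2$, which falls under the elliptic case below. That case uses only $\lambda=0$.

On any other interval, or on a subinterval of it, centre and rescale $b$. Up to an affine function,
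$$\Phi=a^2\pm b^2+\gamma b^3,\qquad|b|\le\beta,\qquad|\gamma|\beta\lesssim R^{-20}.$$
Whenever we apply Lemma \ref{trans}, we first cut the spectra into $K^C$ convex pieces, so that the conditions on $\Omega_j$ hold.

\smallskip
\emph{The elliptic case.} For the sign $+$, use a Whitney decomposition of $|w|^2$ into pairs of squares, down to side $1$. Separated pairs satisfy \eqref{tr}. Pairs of side $1$ are handled by \eqref{strip}.

\smallskip
\emph{The hyperbolic case.} For the sign $-$, put $\zeta_\pm=a\pm b$, so that $\Phi=\zeta_+\zeta_-+\gamma b^3$. Perform a Whitney decomposition in each variable $\zeta_\pm$, down to
$$\Lambda_0=\max(1,C_0|\gamma|\beta^2),$$
where $C_0$ is a large constant. There are $O(\log^2N)$ pairs of scales.

Consider two rectangles separated in both variables, at scales $\Lambda_+\ge\Lambda_-\ge\Lambda_0$, say. Since $|b|\le\beta$, we have $\Lambda_+\lesssim\Lambda_-+\beta$. Make the rectangles into squares by a dilation preserving $\zeta_+\zeta_-$. The Hessian of the cubic term becomes
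$$O(|\gamma|\beta\Lambda_+/\Lambda_-)=O(|\gamma|\beta+1/C_0).$$
So both components of $n$ have size comparable to $1$. Condition \eqref{tr} holds, and Lemma \ref{trans} applies.

The other products are bounded by sums of terms $|w_Q|^2$, where $Q$ lies in a strip $|a\mp b-a_0|\le\Lambda_0$. If $\Lambda_0=1$, we use \eqref{strip}. Otherwise, after changing the sign of $b$ if necessary, set $b=\beta x$ and $a-b=a_0+\gamma\beta^2y$. Up to an affine function,
$$\Phi=\gamma\beta^3\,(2xy+x^3+\gamma\beta y^2),\qquad|x|\le1,\quad|y|\le C_0 .$$
We use the coordinates $|\gamma\beta^3|^{1/2}(x,y)$, in which the Hessian and its inverse are bounded.

We claim that \emph{among any four points with $|x_i-x_j|\ge1/R$ for $i\ne j$, two satisfy \eqref{tr}.} Let $m_{ij}=O(R)$ be the slope of the chord from the $i$-th point to the $j$-th. Up to $O(R^{-18})$, the vector $n$ is parallel to $(1,-m_{ij}-\frac32(x_i+x_j))$, and the two Hessians take on this vector the absolute values $|4m_{ij}+6x_j|$ and $|4m_{ij}+6x_i|$. Draw an arrow $i\to j$ if $|4m_{ij}+6x_i|\le R^{-3}$. For a pair with no arrow, both values $|H(n,n)|$ are $\gtrsim R^{-5}$, so \eqref{tr} holds. If all six pairs carry an arrow, some point emits two, say $i\to j$ and $i\to k$. Then $4m_{jk}=-6x_i+O(R^{-2})$, so there is no arrow between $j$ and $k$. This contradiction proves the claim.

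Divide the range of $x$ into $R$ equal intervals $S$. At a given point $(t,\alpha)$, call $S$ significant if $|w_{Q\cap S}|\ge|w_Q|/2R$. If at most six intervals are significant, then $|w_Q|\le12\max_S|w_{Q\cap S}|$. Otherwise four significant intervals are pairwise nonadjacent. Each of them contains a square $\Omega$ of a fixed grid of side $K^{-30}$ in $(x,y)$, with $|w_{Q\cap\Omega}|\ge K^{-C}|w_Q|$. By the claim, Lemma \ref{trans} applies to two of these squares. Therefore
$$|w_Q|^2\lesssim\sum_S|w_{Q\cap S}|^2+K^C\sum_{\Omega,\Omega'}|w_{Q\cap\Omega}\,w_{Q\cap\Omega'}|,$$
where the last sum is over pairs to which Lemma \ref{trans} applies.

Let $D(E)$ be the best constant in Proposition \ref{sums} for sums with $b$ in the interval $E$. We have shown that
$$D(E)\lesssim\log^2N\,\big(\max_SD(S)+R^C\big),\qquad|S|=|E|/R .$$
After $O(1/\delta)$ steps, the intervals have length at most $1$ in the original variable $b$. Then $\Lambda_0=1$, and the term $D(S)$ is absent. Hence $D(E)\la1$. This proves Proposition \ref{sums}, and with it Theorems \ref{th2} and \ref{th1}. \qed

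\end{document}
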